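\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sys}{{\rm sys}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\fl}{{\rm fl}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hyp}{{\mathbb H}^2}
\newcommand{\G}{{\mathcal G}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Maximal systoles and a uniform Ehrenpreis theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest systole of a closed hyperbolic surface of genus $g$ is attained, up to a factor $1-\eps$, by a cover of genus $O(g)$ of any prescribed surface. In particular, arithmetic surfaces realize the optimal growth rate of both the systole and the homology systole. This follows from a version of the Ehrenpreis conjecture that is uniform in the genus: two surfaces of genera $g$ and $h$, with systoles bounded below, have $(1+\eps)$-bilipschitz covers of genus $O(gh)$. The argument also gives a new and short proof of the theorem of Kahn and Markovic.
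\end{abstract}

\maketitle

\section{Introduction}

The systole $\sys(S)$ of a hyperbolic surface $S$ is the length of its shortest closed geodesic, and the homology systole $\sys^h(S)$ is the length of the shortest one that is non-zero in homology. Among closed orientable surfaces of genus $g$ the systole has a maximum $\sys_g$, and Parlier \cite{pa} showed that this is also the maximum of $\sys^h$. Since the work of Schmutz Schaller \cite{sc93,sc98}, the search for maximal surfaces has been guided by the expectation that the best ones are arithmetic. For surfaces with cusps there is a theorem in this direction: the principal congruence subgroups of $\PSL_2(\Z)$ are maximal in their signatures \cite{sc94,ad}.

For closed surfaces of large genus the main question is the value of
$$
\limsup_{g\to\infty}\frac{\sys_g}{\log g}.
$$
Comparing areas shows that it is at most $2$, and Fortier Bourque and Petri \cite{fp} have improved the additive term in that bound. Congruence covers of arithmetic surfaces show that it is at least $4/3$ \cite{bs,ksv}, and Cai \cite{cai} has constructed surfaces with systole $(1-o(1))\log g$ in every large genus. An upper bound of $4/3$ is announced in the preprint \cite{bm}; nothing below depends on it. None of this work relates an individual maximal surface to an arithmetic one.

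Our purpose is to establish such a relation. We prove that whatever systole can be achieved in moduli space can nearly be achieved, in comparable genus, by the covers of a single surface chosen in advance. Unless stated otherwise, surfaces are closed, connected and orientable, and covers are finite and unbranched.

\begin{theorem}\label{thm:sys}
Let $X$ be a hyperbolic surface and let $\eps>0$. There is a constant $C=C(X,\eps)$ such that, for every $g\geq 2$, the surface $X$ has a cover of genus between $g$ and $Cg$ whose systole is at least $(1-\eps)\,\sys_g$. Consequently, as $X'$ runs over the covers of $X$,
$$
\limsup_{X'}\frac{\sys(X')}{\log {\rm genus}(X')}=\limsup_{X'}\frac{\sys^h(X')}{\log {\rm genus}(X')}=\limsup_{g\to\infty}\frac{\sys_g}{\log g}.
$$
\end{theorem}

If $X$ is arithmetic, so are its covers. Thus arithmetic surfaces are asymptotically maximal, and an asymptotic upper bound for the systoles of the covers of one surface holds for all surfaces. The theorem is deduced in section \ref{sec:sys} from the following, which is our main result.

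\begin{theorem}\label{thm:main}
For all $r,\eps>0$ there is a constant $D=D(r,\eps)$ with the following property. Any two hyperbolic surfaces of genera $g$ and $h$, both with systole at least $r$, have covers of genus at most $Dgh$ between which there is a $(1+\eps)$-bilipschitz homeomorphism.
\end{theorem}

Without the bound on the genus this is the Ehrenpreis conjecture, proved by Kahn and Markovic \cite{km}. Luo \cite{luo} has made their theorem effective, with degrees polynomial in $1/\eps$ and constants depending on the two surfaces. Theorem \ref{thm:sys} needs control of a different kind, since one of the surfaces has arbitrarily large genus and the degree over it has to stay bounded. The covers in \cite{km,luo} are assembled from pairs of pants, whose cuffs are at least as long as the systole.

Our construction, given in section \ref{sec:proof}, is local. It uses neither pants nor mixing, and it does not rely on \cite{km}. We approximate the unit tangent bundle of the $(2,3,7)$ orbifold by a finite set, and the holonomy of $S$ by permutations of that set. Around each cell of a Voronoi decomposition the permutations fail to close up by a very small amount. We repair this by allowing random transitions along a sparse set of edges, and then glue the resulting labelled cells into a cover.

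Several ingredients are borrowed. The approximation by permutations is due to Lax \cite{lax}. Bowen \cite{bo} used finite models of this kind to perturb free groups into lattices, where there are no cells to close up. Gluing labelled pieces and then unwrapping their boundaries is familiar from \cite{wi,wo}, and lemma \ref{lem:frag} is a discrete relative of the fragmentation of volume preserving diffeomorphisms.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $G=\PSL_2(\R)$ and let $\Lambda<G$ be the $(2,3,7)$ triangle group. Nearly all the work goes into comparing a surface of large systole with this one group.

\begin{proposition}\label{prop:main}
There is a universal constant $\ell_0$ such that for every $\eps>0$ there is a $D_0(\eps)$ with the following property. Every hyperbolic surface $S$ with $\sys(S)\geq\ell_0$ has a cover of degree at most $D_0(\eps)$ which is $(1+\eps)$-bilipschitz to $\Lambda'\backslash\Hyp$, for some torsion free subgroup $\Lambda'<\Lambda$ of finite index.
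\end{proposition}

Throughout, the constants implied by $O(\cdot)$ are universal. In particular, they do not depend on $S$ or on the small parameters $\rho$ and $\delta$ introduced below.

\medskip
\noindent{\bf Permutations.}
Give the Lie algebra $\mathfrak g$ of $G$ the norm $|\xi|^2={\rm tr}(\xi\xi^T)$, and give $G$ the associated left invariant metric. This metric descends to the closed $3$-manifold $Z=\Lambda\backslash G$. The group $G$ acts on $Z$ on the right, preserving the normalized volume $\mu$, and the elements of a compact subset of $G$ act by uniformly Lipschitz maps. The fundamental group of $Z$ is $\langle a,b,c\mid a^2=b^3=c^7=abc\rangle$ \cite{mi}. This group is perfect, so
\begin{equation}\label{eq:h1}
H_1(Z;\Z)=0.
\end{equation}
This is our reason for choosing $\Lambda$.

Fix $\rho_0>0$ so small that, for every $z\in Z$, the map $b\mapsto zb$ is an isometry from the ball $B(1,\rho_0)\subset G$ onto $B(z,\rho_0)$. For $\rho\leq\rho_0$, the volume $V(\rho)=\mu(B(z,\rho))$ is independent of $z$, and it is asymptotic to a multiple of $\rho^3$. After decreasing $\rho_0$ we therefore have
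\begin{equation}\label{eq:vol}
V(\rho)\leq 128\,V(\rho/5)\qquad\text{for }\rho\leq\rho_0 .
\end{equation}

For each $\delta>0$, fix a partition of $Z$ into finitely many sets of equal measure and of diameter at most $\delta$. (Take a fine triangulation, trade a little measure between adjacent simplices until all measures are rational, and subdivide.) Choose a point in each set. Let $F$ be the set of chosen points, let $m=|F|$, and let $Q_x$ be the set containing $x\in F$.

Permutations of $F$ act on the right. We say that a permutation $P$ {\it follows} $b\in G$ if $d(xP,xb)=O(\delta)$ for all $x\in F$. We only use this notion for $b$ in a universal compact set, so it is preserved by inverses and by products of bounded length. The matrix
$$
K_b(x,y)=m\,\mu(Q_xb\cap Q_y)
$$
is doubly stochastic. By Birkhoff's theorem it is a convex combination of permutation matrices. Each permutation $P$ that occurs satisfies $Q_xb\cap Q_{xP}\neq\emptyset$ for all $x$, and hence follows $b$.

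\begin{lemma}\label{lem:frag}
Let $\rho>0$ and $A\geq1$. If $\delta$ is small enough, then every permutation $\sigma$ of $F$ that moves points by at most $A\delta$ is a product of three permutations all of whose orbits have diameter at most $\rho/4$.
\end{lemma}

\begin{proof}
Fix a smooth triangulation of $Z$ whose simplices have diameter at most $\rho/16$. For $z\in Z$, let $\alpha(z)$ be the vertex at which the barycentric coordinate of $z$ is largest, with ties broken by a fixed ordering. The {\it pieces} $\alpha^{-1}(v)$ have non-empty interior and boundary of measure zero. The largest coordinate is always at least $1/4$. So if $z$ and $z'$ are close enough, then $\alpha(z)$ and $\alpha(z')$ are equal or joined by an edge. For small $\delta$ we can thus define a simplicial $1$-cycle
$$
\fl(\sigma)=\sum_{x\in F}\,[\alpha(x),\alpha(x\sigma)],
$$
where degenerate edges count as zero.

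Call $x$ {\it interior} if $\alpha(x\sigma)=\alpha(x)$. If $x$ is not interior, then $Q_x$ lies within $(A+1)\delta$ of the boundary of a piece. Hence, as $\delta\to0$ and uniformly in $\sigma$, only $o(m)$ points are not interior, whereas each piece contains a fixed positive proportion of $F$. In particular $\|\fl(\sigma)\|_1=o(m)$. By \eqref{eq:h1} we can fill each element of a basis of the group of $1$-cycles. It follows that $-\fl(\sigma)=\partial\beta$ for an integral $2$-chain $\beta$ with $\|\beta\|_1=o(m)$.

Write $\beta$ as a sum of $\|\beta\|_1$ oriented triangles. For each of them, choose an interior point in each of the three corresponding pieces, and permute these three points cyclically according to the orientation. For small $\delta$ there is room to choose all the points distinct. Let $\tau$ be the product of the resulting disjoint $3$-cycles. Since $\tau$ only moves interior points, the permutation $\tau\sigma$ sends every point into the same or an adjacent piece, and
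$$
\fl(\tau\sigma)=\fl(\tau)+\fl(\sigma)=0.
$$
So for any two adjacent pieces, $\tau\sigma$ sends as many points from the first to the second as from the second to the first. Let $\iota$ be an involution that exchanges these two sets of points, for every pair of adjacent pieces, and fixes all other points. Then $\pi=\iota\tau\sigma$ preserves every piece, and $\sigma=\tau^{-1}\iota\pi$. Each orbit of $\tau^{-1}$, $\iota$ or $\pi$ lies in a union of pairwise adjacent pieces, and so has diameter at most $3\rho/16$.
\end{proof}

The next lemma is the heart of the proof. It realizes an arbitrary small permutation by a random walk whose individual steps have laws that do not depend on that permutation. Set
$$
k=1536=3\cdot2\cdot256 .
$$

\begin{lemma}\label{lem:walk}
Let $\rho\leq\rho_0$ and $A\geq1$, and let $\delta$ be small enough. There are elements $b_1,\dots,b_M\in B(1,\rho)$, permutations $P_1,\dots,P_M$ that follow them, and an integer $N_0$, with the following property. For every permutation $\sigma$ that moves points by at most $A\delta$, there is a random sequence $(c_0,\dots,c_k)$ in $F$ such that:
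\begin{enumerate}[\rm(i)]
\item $c_k=c_0\sigma$;
\item the pair $(c_{i-1},c_i)$ has the law of $(x,xP_j)$ if $i$ is odd, and of $(x,xP_j^{-1})$ if $i$ is even, where $x\in F$ and $j\in\{1,\dots,M\}$ are uniform and independent;
\item every outcome has probability in $\frac{1}{N_0}\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\delta\leq\rho/20$. The average of $K_b$ over $b\in B(1,\rho)$, with respect to Haar measure, has entries
$$
m\int_{Q_x}\frac{\mu(B(z,\rho)\cap Q_y)}{V(\rho)}\,d\mu(z).
$$
This equals $1/(mV(\rho))$ when $d(x,y)\leq\rho/2$. The average is a convex combination of permutations that follow elements of $B(1,\rho)$. Approximating the coefficients by rationals, we obtain a matrix $K=\frac1M\sum_jP_j$ with
\begin{equation}\label{eq:K}
K(x,y)\geq\frac1{2mV(\rho)}\qquad\text{whenever }d(x,y)\leq\rho/2 .
\end{equation}

First let $\pi$ be a permutation whose orbits have diameter at most $\rho/4$. In each orbit choose a point $o$. For $x$ in that orbit, let $\lambda_x$ be the uniform probability on the points of $F$ within distance $\rho/4$ of $o$. There are at least $mV(\rho/5)$ such points, because their sets $Q_y$ cover $B(o,\rho/5)$, and all of them are within $\rho/2$ of $x$. With $q=256$, the inequalities \eqref{eq:vol} and \eqref{eq:K} give
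$$
\tfrac1q\lambda_x\leq K(x,\cdot),\qquad\text{and by construction}\qquad\lambda_{x\pi}=\lambda_x.
$$

Choose $x\in F$ and $T\in\{1,\dots,q\}$ uniformly and independently. For $0\leq i\leq q$, set $x_i=x$ if $i<T$ and $x_i=x\pi$ if $i\geq T$. Choose $y_T$ with law $\lambda_x$. For $1\leq i\leq q$ with $i\neq T$ we have $x_{i-1}=x_i$, and we choose $y_i$ with law
$$
\tfrac q{q-1}\left(K(x_i,\cdot)-\tfrac1q\lambda_{x_i}\right).
$$
Given $T$, each $x_i$ is uniform. Since $\lambda_{x_{T-1}}=\lambda_{x_T}$, each of the pairs $(x_{i-1},y_i)$ and $(x_i,y_i)$ takes the value $(u,v)$ with probability
$$
\tfrac1m\left(\tfrac1q\lambda_u(v)+K(u,v)-\tfrac1q\lambda_u(v)\right)=\tfrac1mK(u,v).
$$
Thus $x_0,y_1,x_1,\dots,y_q,x_q$ is a walk of $2q$ steps from $x$ to $x\pi$ that satisfies (ii).

For a general $\sigma$, run three such walks one after the other, using lemma \ref{lem:frag}. All probabilities are rational and there are finitely many permutations $\sigma$, so there is a common denominator $N_0$.
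\end{proof}

\medskip
\noindent{\bf Cells and arcs.}
We identify $G$ with the unit tangent bundle of $\Hyp$. Let $\kappa_\theta$ be the rotation by $\theta$ about the base point, and set
$$
a_d=\begin{pmatrix}e^{d/2}&0\\0&e^{-d/2}\end{pmatrix},\qquad Y(\theta)=\Ad(\kappa_\theta)\begin{pmatrix}0&1\\0&0\end{pmatrix}.
$$
Suppose that the foot of $p'\in G$ lies at distance $d$ from the foot of $p\in G$, in a direction making an angle $\theta$ with $p$. Then $p^{-1}p'=\kappa_\theta a_d\kappa_{\theta'}$ for some $\theta'$, and therefore
\begin{equation}\label{eq:contract}
|\Ad(p'^{-1}p)\,Y(\theta)|=e^{-d}.
\end{equation}
The vectors $Y(\theta)$ run once around a non-degenerate conic in the projective plane of $\mathfrak g$, so any three of them are independent. By compactness there is a constant $C_0$ such that
\begin{equation}\label{eq:basis}
\max_i|y_i|\leq C_0\Big|\sum_{i=1}^3y_iY(\theta_i)\Big|\qquad\text{whenever }|\theta_i-i\pi/2|\leq\pi/6\text{ for }i=1,2,3.
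\end{equation}

Let $R$ be a large universal constant, to be fixed in the next lemma. Set $\ell_0=10(R+2)$, and let $S$ be a surface with $\sys(S)\geq\ell_0$. Take a maximal $(R+1)$-separated subset of $S$ and perturb it generically. This gives an $R$-separated and $(R+2)$-dense set whose Voronoi decomposition has trivalent vertices. The cells are embedded convex polygons, two cells share at most one side, and the number of sides of a cell is bounded in terms of $R$. Choose a unit tangent vector $p_f$ at the center of each cell $f$, and measure directions at the center from it. We write $d(f,f')$ for the distance between the centers of adjacent cells.

\begin{lemma}\label{lem:cells}
If $R$ is large enough, the following hold.
\begin{enumerate}[\rm(i)]
\item For every cell $f$, we have $\sum_{f'}e^{-d(f,f')}\leq1/(2C_0)$, where $f'$ runs over the neighbors of $f$.
\item There are paths $W_{f,i}\subset\partial f$, for all cells $f$ and $i=0,1,2,3$, each with $2k-1$ edges and all pairwise disjoint, such that the centers of the cells across $W_{f,i}$ are seen from the center of $f$ in directions within $\pi/6$ of $i\pi/2$.
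\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $R\leq d(f,f')\leq2R+4$. Suppose two neighbors with $d(f,f')\in[n,n+1]$ are seen at an angle $\theta$ from each other. The law of cosines gives
$$
\cosh R\leq\cosh1+\sinh^2(n+1)\,(1-\cos\theta).
$$
So the number of such neighbors is at most an absolute constant times $e^{n-R/2}$. The sum in (i) is then at most an absolute constant times $Re^{-R/2}$, which tends to $0$.

(ii) The bisector between $f$ and a neighbor is at distance at least $R/2$ from the center of $f$. It is therefore seen within an angle $\omega$ of the direction of that neighbor, where $\sin\omega=1/\cosh(R/2)$. Hence the sector of directions within $\pi/8$ of $i\pi/2$ contains at least $\pi/(8\omega)-2$ consecutive sides of $f$. Let $\mathcal W_{f,i}$ be the set of paths made of $2k-1$ consecutive sides of $f$ in this sector. For large $R$ it has at least $24k^2$ elements, and $\omega\leq\pi/24$.

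Form a graph on the disjoint union of the sets $\mathcal W_{f,i}$ by joining two paths when they share a vertex. A path has $2k$ vertices, and a vertex lies on at most $6k$ paths, so the degrees are at most $12k^2$. Haxell's theorem \cite{ha} states that if the vertices of a graph of maximal degree at most $\Delta$ are partitioned into classes of size at least $2\Delta$, then some independent set contains a vertex of every class. This provides the paths $W_{f,i}$.
\end{proof}

We fix such an $R$ from now on, and we orient each $W_{f,i}$ as $\partial f$. We single out some of the edges, which we call {\it arcs}:
\begin{itemize}
\item the $k$ {\it walking arcs} of $f$ are the first, third, \dots, $(2k-1)$-st edges of $W_{f,0}$;
\item the three {\it steering arcs} of $f$ are the first edges of $W_{f,1}$, $W_{f,2}$ and $W_{f,3}$.
\end{itemize}
All other edges are called {\it fixed}. No two arcs share a vertex, so every vertex meets at least two fixed edges.

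Choose a unit tangent vector at each vertex $v$, also denoted by $v$. Lifting a cell $f$ to $\Hyp$, set $s_{f,v}=p_f^{-1}v\in G$ for $v\in\partial f$. For an edge $e$ from $u$ to $v$, set $t_e=u^{-1}v=s_{f,u}^{-1}s_{f,v}$, where $f$ is either adjacent cell. These elements do not depend on the lift, and they lie in a universal compact set. The product of the $t_e$ around any cell is $1$.

We now perturb the $t_e$ in a prescribed way on the walking arcs, and compensate on the steering arcs.

\begin{lemma}\label{lem:steer}
For every $b$ in a universal neighborhood of $1\in G$, there are elements $t_e(b)\in G$, at distance $O(d(1,b))$ from $t_e$ and inverted when $e$ is reversed, such that:
\begin{enumerate}[\rm(i)]
\item $t_e(b)=t_e$ if $e$ is fixed;
\item if $e$ is the $i$-th walking arc of $f$, going from $u$ to $v$, then $t_e(b)=s_{f,u}^{-1}\,b^{\pm1}s_{f,v}$, with sign $+$ for odd $i$ and sign $-$ for even $i$;
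\item the product of the $t_e(b)$ around any cell is $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an edge $e$ from $u$ to $v$, oriented as $\partial f$, write $t_e(b)=s_{f,u}^{-1}\exp(\xi_{f,e})s_{f,v}$. Let $f'$ be the cell on the other side and $\bar e$ the reversed edge. The condition $t_{\bar e}(b)=t_e(b)^{-1}$ is ensured by setting
$$
\xi_{f',\bar e}=-\Ad(p_{f'}^{-1}p_f)\,\xi_{f,e}.
$$
So it suffices to specify $\xi$ on one side of each edge.

Let $b=\exp w$. We take $\xi_{f,e}=0$ on fixed edges and $\xi_{f,e}=\pm w$ on the walking arcs of $f$. On the $i$-th steering arc of $f$ we take $\xi_{f,e}=y_{f,i}Y(\theta_{f,i})$, where $\theta_{f,i}$ is the direction of the neighbor across that arc and $y_{f,i}\in\R$ is an unknown. Condition (iii) asks for the vanishing, for every $f$, of
$$
\log\prod_{e\subset\partial f}\exp(\xi_{f,e})=(Ly)_f+(Bw)_f+\mathcal R_f(y,w).
$$
Here $L$ and $B$ are linear, and $\mathcal R$ vanishes to second order at the origin. We use supremum norms over the cells. Each product has a bounded number of factors, and each $\xi_{f,e}$ is linear in $(y,w)$ with bounded coefficients. Hence $\|B\|=O(1)$, and the derivative of $\mathcal R$ has norm $O(\|y\|+|w|)$.

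The vector $(Ly)_f$ is the sum of $\sum_iy_{f,i}Y(\theta_{f,i})$ and of one term for each steering arc of a neighbor $f'$ that lies on $\partial f$. By \eqref{eq:contract}, such a term has norm at most $e^{-d(f,f')}\|y\|$. Consider a cell where $|y_{f,i}|$ is maximal. Then \eqref{eq:basis} and lemma \ref{lem:cells}(i) give
$$
\|Ly\|\geq\frac{\|y\|}{C_0}-\frac{\|y\|}{2C_0}.
$$
The source and target of $L$ have the same finite dimension, so $L$ is invertible and $\|L^{-1}\|\leq2C_0$. For $|w|$ below a universal constant, the map $y\mapsto-L^{-1}(Bw+\mathcal R(y,w))$ is thus a contraction of a ball of radius $O(|w|)$. Its fixed point is the required solution.
\end{proof}

\medskip
\noindent{\bf Labels.}
A {\it labelling} of a cell is a map from its vertices to $F$. We now combine lemmas \ref{lem:walk} and \ref{lem:steer}.

\begin{lemma}\label{lem:label}
For every small enough $\rho$ there are a number $\delta$ and an integer $N$, both independent of $S$, such that the following holds. There are permutations $P_e$ of $F$ for the fixed edges, inverted when $e$ is reversed, and there is a list of $N$ labellings of each cell, such that:
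\begin{enumerate}[\rm(i)]
\item in every labelling, the labels at the ends of a fixed edge $e$ have the form $(x,xP_e)$;
\item each pair of labels at the ends of an arc occurs equally often in the lists of the two adjacent cells;
\item in each list, each label occurs $N/m$ times at each vertex;
\item in every labelling, the labels $(x,y)$ at the ends of any edge $e$ satisfy $d(xt_e,y)=O(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta\leq\rho$, $b_j$, $P_j$ and $N_0$ be given by lemma \ref{lem:walk}, for a universal constant $A$ that will appear in a moment. For every oriented edge $e$ and every $j\leq M$, we choose a permutation $P_{e,j}$ that follows $t_e(b_j)$, with $P_{\bar e,j}=P_{e,j}^{-1}$, in the following way.

Let $v_0,\dots,v_{2k-1}$ be the vertices of a path $W_{f,0}$, and choose permutations $T_n$ that follow $s_{f,v_n}$. For the edge $e$ from $v_{n-1}$ to $v_n$, set
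$$
P_{e,j}=T_{n-1}^{-1}T_n\ \text{ if $e$ is fixed},\qquad P_{e,j}=T_{n-1}^{-1}P_j^{\pm1}T_n\ \text{ if $e$ is a walking arc},
$$
with signs as in lemma \ref{lem:steer}. There is no conflict between different cells, since the paths $W_{f,0}$ are disjoint. On the remaining edges choose any $P_{e,j}$ that follows $t_e(b_j)$, taking it independent of $j$ when $e$ is fixed. For a fixed edge we write $P_e=P_{e,j}$.

Let $\nu_e$ be the law of $(x,xP_{e,j})$ for uniform independent $x$ and $j$. Reversing $e$ exchanges the two coordinates of $\nu_e$.

\medskip
\noindent{\bf Claim.} {\it Each cell $f$ has a random labelling, with probabilities in $\frac1{MN_0}\Z$, such that the labels at the ends of each side $e$ have law $\nu_e$.}
\medskip

Since $k$ is even, the product of the $P_{e,j}$ along $W_{f,0}$ telescopes to $T_0^{-1}T_{2k-1}$. Let $U_j$ be their product along the rest of $\partial f$, from $v_{2k-1}$ to $v_0$. By lemma \ref{lem:steer}(iii), the permutation $T_0^{-1}T_{2k-1}U_j$ follows $1\in G$. Hence
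$$
\sigma_j=(T_{2k-1}U_jT_0^{-1})^{-1}
$$
moves points by at most $A\delta$, for a universal constant $A$.

Choose $j$ uniformly, and then choose $(c_0,\dots,c_k)$ according to lemma \ref{lem:walk} applied to $\sigma_j$. Give $v_n$ the label $c_{\lceil n/2\rceil}T_n$, and continue from $v_{2k-1}$ around the rest of $\partial f$ using the permutations $P_{e,j}$. We return to $v_0$ with the label
$$
c_kT_{2k-1}U_j=c_0\sigma_jT_{2k-1}U_j=c_0T_0,
$$
so the labelling is well defined. Given $j$, every label is uniform in $F$. This shows that the labels have law $\nu_e$ on every side of $f$ other than its walking arcs. On the walking arcs of $f$ they have law $\nu_e$ by lemma \ref{lem:walk}(ii). This proves the claim.

Set $N=MN_0$, and list the labellings of each cell with multiplicity $N$ times their probability. Properties (i), (ii) and (iii) follow from the claim. Property (iv) holds because $P_{e,j}$ follows $t_e(b_j)$, which is within $O(\rho)$ of $t_e$.
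\end{proof}

\medskip
\noindent{\bf Building the cover.}
The labelled cells fit together along the arcs, but not yet along the fixed edges. To match them there we use the following lemma, in which surfaces and covers may be disconnected.

\begin{lemma}\label{lem:unwrap}
Let $\Sigma$ be a compact orientable surface each of whose components has non-empty boundary and negative Euler characteristic. Let $\partial\Sigma\to\mathcal C$ be a covering map of closed $1$-manifolds, of degree at most $n$, and set $E=(3n)!$. Then $\Sigma$ has a cover of degree $6E$ in which every boundary circle covers a component of $\mathcal C$ with degree exactly $E$.
\end{lemma}

\begin{proof}
We take three covers in succession. A planar component has at least three boundary circles. The homomorphism to $\Z/3$ that sends three of them to $1$, and the others to $0$, defines a cover of genus one. Over each of the other components we take three disjoint copies. Now every component has positive genus, and every boundary circle has degree at most $3n$ over $\mathcal C$.

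Next, over each component, take a connected double cover that extends over the closed surface obtained by capping the boundary with disks. The boundary circles of each new component come in pairs $c^+,c^-$ with the same degree $d_c\leq3n$ over $\mathcal C$.

Finally, orient these circles as the boundary. They span a direct summand of first homology, and the only relation among the circles of a component is that their sum vanishes. So there is a homomorphism to $\Z/E$ with $c^\pm\mapsto\pm d_c$ for every pair. In the associated cover of degree $E$, each circle over $c^\pm$ has degree $E/d_c$ over $c^\pm$, and hence degree $E$ over $\mathcal C$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:main}]
Let $\rho$ be small, in a way that will depend only on $\eps$, and apply lemma \ref{lem:label}. Let $\G\subset S$ be the graph formed by the fixed edges, which contains all the vertices. Let $\N$ be a thin regular neighborhood of $\G$, and let $\Sigma$ be the closure of $S\setminus\N$. Then $\Sigma$ consists of the slightly shrunken cells, glued along the arcs. It retracts onto the graph dual to the arcs, in which all degrees are at least $3$. So every component of $\Sigma$ has negative Euler characteristic. All degrees in $\G$ are at least $2$, so no component of $\N$ is a disk.

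The permutations $P_e$ define a cover $\G_F\to\G$ of degree $m$, whose vertices are the pairs $(v,x)$ with $x\in F$. Let $\N_F\to\N$ be the corresponding cover. Take $N$ copies of each shrunken cell, one for each labelling in its list. By lemma \ref{lem:label}(ii), we can glue these copies along the arcs so that the labels agree. This yields a cover $\Sigma_F\to\Sigma$ of degree $N$.

By lemma \ref{lem:label}(i), a labelling lifts to $\G_F$ each path of fixed edges in the boundary of its cell. As the labels agree along the arcs, these lifts define a map
$$
\partial\Sigma_F\longrightarrow\partial\N_F
$$
over the identification $\partial\Sigma=\partial\N$. By lemma \ref{lem:label}(iii), it is a covering map of constant degree $n=N/m$.

Let $E=(3n)!$. Apply lemma \ref{lem:unwrap} to $\Sigma_F$ with $\mathcal C=\partial\N_F$. In the resulting cover, each component of $\partial\N_F$ is covered by $6n$ boundary circles of degree $E$. Apply the lemma also to the components of $\N_F$ of negative Euler characteristic, using the identity map on their boundary and the same $n$. Over each annulus of $\N_F$, take six copies of its connected cover of degree $E$. In $n$ copies of this cover of $\N_F$, each component of $\partial\N_F$ is again covered by $6n$ circles of degree $E$.

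We can therefore glue the two surfaces along their boundaries, by homeomorphisms that commute with the maps to $\partial\N_F$. The result is a closed surface that covers $S$ with degree $6NE$. Let $S'=\Gamma'\backslash\Hyp$ be one of its components. Its degree over $S$ is bounded in terms of $\rho$ alone.

The cell decomposition lifts to $S'$. Every vertex $v$ of $S'$ lies over a vertex of $\G_F$, and so carries a label $x(v)\in Z$. On each cell of $S'$ these labels form one of the listed labellings. It remains to turn the labels into a map.

Lift the cells, tangent vectors and labels to $\Hyp$. By lemma \ref{lem:label}(iv), for each edge $e$ from $u$ to $v$ there is an $n_e\in G$ with
$$
x(u)\,t_en_e=x(v),\qquad d(1,n_e)=O(\rho),
$$
and for small $\rho$ it is unique. The product of the $t_en_e$ around a cell, or along an edge and back, is within $O(\rho)$ of $1$ and fixes a point of $Z$. For small $\rho$ it is therefore trivial. As $\Hyp$ is simply connected, the labels have lifts $\tilde x(v)\in G$ with $\tilde x(v)=\tilde x(u)t_en_e$ along every edge. Such a family of lifts is unique up to left multiplication by $\Lambda$. Hence there is a homomorphism $\varphi:\Gamma'\to\Lambda$ with $\tilde x(\gamma v)=\varphi(\gamma)\tilde x(v)$.

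Consider the isometries $I_v=\tilde x(v)v^{-1}$ of $\Hyp$. They satisfy
$$
I_{\gamma v}=\varphi(\gamma)I_v\gamma^{-1},\qquad I_u^{-1}I_v=v\,n_e\,v^{-1}\quad\text{for an edge $e$ from $u$ to $v$}.
$$
The isometry $I_u^{-1}I_v$ moves the points at bounded distance from $v$ by $O(\rho)$. For the center $p$ of each cell, choose a vertex $v(p)$ of that cell in a $\Gamma'$-equivariant way, and set $\psi(p)=I_{v(p)}p$. Then $\psi$ is $\varphi$-equivariant. On $p$ and the centers of the neighboring cells, $\psi$ differs from the isometry $I_{v(p)}$ by $O(\rho)$.

Extend $\psi$ over the triangles of the dual Delaunay triangulation, using barycentric coordinates in the hyperboloid model. These triangles have sides of length at least $R$ and circumradius at most $R+2$, so they belong to a compact family of non-degenerate triangles. If $\rho$ is small in terms of $\eps$, then $\psi$ is orientation preserving and $(1+\eps)$-bilipschitz on each of them. Moreover, the image angles around each center add up to a multiple of $2\pi$ that is close to $2\pi$, hence to $2\pi$. So $\psi$ is a local homeomorphism that changes the lengths of paths by a factor of at most $1+\eps$. It is then a covering map of $\Hyp$, and thus a $(1+\eps)$-bilipschitz homeomorphism.

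Since $\psi$ is equivariant, $\varphi$ is injective and $\Lambda'=\varphi(\Gamma')$ acts freely and cocompactly on $\Hyp$. In particular $\Lambda'$ is torsion free and of finite index in $\Lambda$, and $\psi$ descends to the required map $S'\to\Lambda'\backslash\Hyp$.
\end{proof}

To pass from $\ell_0$ to an arbitrary lower bound on the systole, we need one more lemma.

\begin{lemma}\label{lem:thick}
For every $r>0$ there is a $D_1(r)$ such that every surface $S$ with $\sys(S)\geq r$ has a cover of degree at most $D_1(r)$ with systole at least $\ell_0$.
\end{lemma}

\begin{proof}
We first show that any family $\mathcal A$ of disjoint simple closed geodesics can be unwrapped in degree at most $16$, so that none of them has a closed lift of the same length.

Suppose $\mathcal A$ contains separating curves, and cut $S$ along them. Each piece with a single boundary circle has positive genus. Choose a non-separating simple closed curve in each such piece, and take the double cover dual to their union. Each side of a separating curve of $\mathcal A$ contains such a piece, so its preimage is connected. It follows that all components of the preimage of $\mathcal A$ are non-separating. If $\mathcal A$ has no separating curves we skip this step.

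The graph dual to the resulting family of curves has no bridge. By Jaeger's theorem \cite{ja}, every finite bridgeless graph has a $1$-cycle with coefficients in $(\Z/2)^3$ that is non-zero on every edge. Intersection with this cycle is a homomorphism to $(\Z/2)^3$ that is non-zero on every curve of the family. The associated cover unwraps them all.

Now suppose $r\leq\sys(S)<\ell_0$. A closed geodesic of length less than $2\,\sys(S)$ is simple, since otherwise it would split into two geodesic loops. By comparing areas in $\Hyp$, each such geodesic meets a number of others that is bounded in terms of $r$. So these geodesics can be divided into boundedly many families of disjoint curves. Take a common cover of the covers that unwrap the families. It has bounded degree and systole at least $2\,\sys(S)$. It suffices to repeat this at most $\lceil\log_2(\ell_0/r)\rceil$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
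Let $S$ and $X$ be the two surfaces, of genera $g$ and $h$. Choose $\eps'$ with $(1+\eps')^2=1+\eps$, and set $D_2=D_0(\eps')D_1(r)$. By lemma \ref{lem:thick} and proposition \ref{prop:main}, they have covers $S_1$ and $X_1$, of degree at most $D_2$, which are $(1+\eps')$-bilipschitz to $\Lambda_S\backslash\Hyp$ and $\Lambda_X\backslash\Hyp$ for finite index subgroups $\Lambda_S,\Lambda_X<\Lambda$.

The orbifold $\Lambda\backslash\Hyp$ has area $\pi/21$, so $[\Lambda:\Lambda_X]\leq84D_2(h-1)$. The subgroup $\Lambda_S\cap\Lambda_X$ determines covers of $S_1$ and $X_1$ that are $(1+\eps)$-bilipschitz to each other. The first has degree at most $[\Lambda:\Lambda_X]$ over $S_1$. Their common genus is therefore at most $1+84D_2^2(g-1)(h-1)$, and we may take $D=84D_2^2$.
\end{proof}

\section{Surfaces with large systole}\label{sec:sys}

We now return to the systole. All that is needed is that it does not decrease in covers and that it changes little under bilipschitz maps.

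\begin{proof}[Proof of Theorem \ref{thm:sys}]
A surface of genus $2$ has cyclic covers of every genus $g\geq2$, so $\sys_g\geq\sys_2$. Let $r=\min(\sys_2,\sys(X))$, and let $h$ be the genus of $X$. Apply Theorem \ref{thm:main} to $X$ and to a surface $S$ of genus $g$ with $\sys(S)=\sys_g$. We obtain $(1+\eps)$-bilipschitz covers $S'$ and $X'$, whose genus lies between $g$ and $D(r,\eps)hg$. They satisfy
$$
\sys(X')\geq\frac{\sys(S')}{1+\eps}\geq(1-\eps)\,\sys_g .
$$
This proves the first statement, with $C=D(r,\eps)h$.

Since $\log(Cg)\sim\log g$, and $\eps$ is arbitrary, the first of the three upper limits is at least the third. Conversely, if $X'$ is a cover of genus $g'$, then $\sys(X')\leq\sys^h(X')\leq\sys_{g'}$, where the last inequality is Parlier's theorem \cite{pa}. So the three limits are equal.
\end{proof}

\begin{remark}
The lower bound on the systole in Theorem \ref{thm:main} cannot be dropped. Fix $X$, and let $S$ have fixed genus and a very short geodesic. Every cover of $S$ of bounded degree also has a very short geodesic, whereas every cover of $X$ has systole at least $\sys(X)$. The proof also uses the compactness of $Z$, and it says nothing about surfaces with cusps.
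\end{remark}

Theorem \ref{thm:sys} does not determine the optimal growth rate of the systole. It reduces that problem to one about the finite index subgroups of a single group, for instance $\Lambda$, which is arithmetic \cite{ta}. The subgroups we produce need not be congruence subgroups, or even normal, and our constants depend on $\eps$ far worse than those of \cite{luo}. It would be interesting to know whether the optimal rate is also attained by normal subgroups, and whether $D(r,\eps)$ can be taken polynomial in $1/\eps$.

\begin{thebibliography}{KSV07}

\bibitem[Ada98]{ad} C.~Adams, \emph{Maximal cusps, collars, and systoles in hyperbolic surfaces}, Indiana Univ. Math. J. \textbf{47} (1998), 419--437.

\bibitem[BM26]{bm} J.~Benavides and P.~Murillo, \emph{Systole and kissing number of closed hyperbolic surfaces}, arXiv:2611.24824.

\bibitem[Bow09]{bo} L.~Bowen, \emph{Free groups in lattices}, Geom. Topol. \textbf{13} (2009), 3021--3054.

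\bibitem[BS94]{bs} P.~Buser and P.~Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. \textbf{117} (1994), 27--56.

\bibitem[Cai26]{cai} Y.~Cai, \emph{A note on surfaces with large systoles}, arXiv:2608.26660.

\bibitem[FP23]{fp} M.~Fortier Bourque and B.~Petri, \emph{Linear programming bounds for hyperbolic surfaces}, arXiv:2302.02540.

\bibitem[Hax01]{ha} P.~E. Haxell, \emph{A note on vertex list colouring}, Combin. Probab. Comput. \textbf{10} (2001), 345--347.

\bibitem[Jae79]{ja} F.~Jaeger, \emph{Flows and generalized coloring theorems in graphs}, J. Combin. Theory Ser. B \textbf{26} (1979), 205--216.

\bibitem[KM15]{km} J.~Kahn and V.~Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. (2) \textbf{182} (2015), 1--72.

\bibitem[KSV07]{ksv} M.~Katz, M.~Schaps and U.~Vishne, \emph{Logarithmic growth of systole of arithmetic Riemann surfaces along congruence subgroups}, J. Differential Geom. \textbf{76} (2007), 399--422.

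\bibitem[Lax71]{lax} P.~D. Lax, \emph{Approximation of measure preserving transformations}, Comm. Pure Appl. Math. \textbf{24} (1971), 133--135.

\bibitem[Luo26]{luo} Q.~Luo, \emph{The effective Ehrenpreis conjecture}, arXiv:2601.02710.

\bibitem[Mil75]{mi} J.~Milnor, \emph{On the $3$-dimensional Brieskorn manifolds $M(p,q,r)$}, Knots, groups, and $3$-manifolds, Ann. of Math. Studies 84, Princeton Univ. Press, 1975, 175--225.

\bibitem[Par12]{pa} H.~Parlier, \emph{The homology systole of hyperbolic Riemann surfaces}, Geom. Dedicata \textbf{157} (2012), 331--338; arXiv:1010.0358.

\bibitem[Sch93]{sc93} P.~Schmutz, \emph{Riemann surfaces with shortest geodesic of maximal length}, Geom. Funct. Anal. \textbf{3} (1993), 564--631.

\bibitem[Sch94]{sc94} P.~Schmutz, \emph{Congruence subgroups and maximal Riemann surfaces}, J. Geom. Anal. \textbf{4} (1994), 207--218.

\bibitem[Sch98]{sc98} P.~Schmutz Schaller, \emph{Geometry of Riemann surfaces based on closed geodesics}, Bull. Amer. Math. Soc. \textbf{35} (1998), 193--214.

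\bibitem[Tak77]{ta} K.~Takeuchi, \emph{Arithmetic triangle groups}, J. Math. Soc. Japan \textbf{29} (1977), 91--106.

\bibitem[Wis00]{wi} D.~T. Wise, \emph{Subgroup separability of graphs of free groups with cyclic edge groups}, Q. J. Math. \textbf{51} (2000), 107--129.

\bibitem[Woo21]{wo} D.~J. Woodhouse, \emph{Revisiting Leighton's theorem with the Haar measure}, Math. Proc. Cambridge Philos. Soc. \textbf{170} (2021), 615--623.

\end{thebibliography}

\end{document}
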